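# Uniqueness and Minimality of Vortices in the $SO(5)$ Model of Superconductivity and Antiferromagnetism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all admissible symmetric vortices of the $SO(5)$ Ginzburg–Landau model with magnetic field, for every Ginzburg–Landau parameter $\kappa>0$ and every degree. Below a critical chemical potential there is exactly one vortex with an antiferromagnetic core. At and above it there is none, and the transition is of second order. This was previously known only for the limiting model $\kappa=\infty$. We then drop the assumption of symmetry. In degree one, the antiferromagnetic core vortex is linearly stable for all $\kappa$. For $\kappa^2<1/2$, the symmetric vortex is the unique minimizer of the free energy among all configurations of its degree. This last result includes conventional type I superconductors.

## 1 Introduction

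In Zhang's $SO(5)$ theory [Z], superconductivity and antiferromagnetism (AF) are two orientations of a single order parameter. Superconductivity is destroyed at the center of a vortex, so AF order may appear there. Arovas, Berlinsky, Kallin & Zhang [ABKZ] predicted such AF cores. The model is described by the free energy

$$
\mathcal F=\frac12\int_{\mathbb R^2}\Big\{|(\nabla-iA)\psi|^2+(\operatorname{curl}A)^2+|\nabla\vec m|^2+g\kappa^2|\vec m|^2+\frac{\kappa^2}{2}(1-|\psi|^2-|\vec m|^2)^2\Big\}dx .
$$

Here $\psi\in\mathbb C$ is the superconducting order parameter, $\vec m\in\mathbb R^3$ is the Néel vector, and $g>0$ measures the chemical potential. A symmetric vortex of degree $d\ge1$ has the form

$$
\psi=f(r)e^{id\theta},\qquad A=\frac{S(r)}{r}\,e_\theta,\qquad \vec m=m(r)\,\vec m_0,\quad |\vec m_0|=1 .
$$

Negative degrees follow by conjugation. With $\Delta=\partial_r^2+r^{-1}\partial_r$ on radial functions, the profiles solve

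$$
\begin{cases}
-\Delta f+\dfrac{(d-S)^2}{r^2}f=\kappa^2(1-f^2-m^2)f,\\[4pt]
-S''+\dfrac1rS'=(d-S)f^2,\\[4pt]
-\Delta m+\kappa^2gm=\kappa^2(1-f^2-m^2)m .
\end{cases}\tag{GL}
$$

A solution is *admissible* if it has finite energy, $f,m\ge0$, and $S(0)=m'(0)=0$. It has a *normal core* if $m\equiv0$, and an *AF core* otherwise.

Alama, Bronsard & Giorgi [ABG1] found all admissible solutions of the limiting system $\kappa=\infty$, in which $S$ is absent. For finite $\kappa$ with $\kappa^2\ge2d^2$, they showed that AF cores bifurcate from the normal core. They left open both the direction of this bifurcation and the number of solutions, although the computations of [ABBG] indicate a second order transition. The normal core itself is unique. This was proved in [ABG2] for $\kappa^2\ge2d^2$, and recently by Murakami [Mu] for all $\kappa$.

We now state our results. The first settles these questions for all values of the parameters.

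**Theorem 1.1.** *For every $\kappa>0$ and $d\ge1$ there is $g^*\in(0,1)$ with the following properties.*

1. *If $g\ge g^*$, the normal core is the only admissible solution of (GL).*
2. *If $0<g<g^*$, there is exactly one more, $(f_g,S_g,m_g)$. It is nondegenerate, and up to the sign of $m$ it is the only minimizer of the energy among symmetric configurations.*
3. *This solution is smooth in $g$, with $\partial_gf_g>0$, $\partial_gS_g>0$ and $\partial_gm_g<0$ for $r>0$. As $g\uparrow g^*$ it tends to the normal core, and*
$$m_g=\sqrt{g^*-g}\;w_0+O\big((g^*-g)^{3/2}\big)$$
*in $H^1$, for some function $w_0>0$.*

The other two results concern configurations without symmetry.

**Theorem 1.2.** *Let $d=1$, $\kappa>0$ and $0<g<g^*$. The second variation of $\mathcal F$ at the AF core vortex is nonnegative on $H^1(\mathbb R^2;\mathbb C\times\mathbb R^2\times\mathbb R^3)$. Its kernel consists of the modes generated by gauge transformations, translations, and rotations of $\vec m_0$.*

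**Theorem 1.3.** *Let $\kappa^2\le1/2$, $g>0$ and $d\ge1$. The symmetric minimizer of Theorem 1.1 minimizes $\mathcal F$ among all smooth $(\psi,A,\vec m)$ such that $|\psi|\to1$ at infinity and $\psi$ has degree $d$. If $\kappa^2<1/2$, it is the only minimizer, up to gauge transformations, translations, and rotations of $\vec m_0$.*

For conventional vortices, Gustafson & Sigal [GS] proved linear stability when $d=1$ or $\kappa^2<1/2$, and instability when $d\ge2$ and $\kappa^2>1/2$; see also [WWY]. Theorem 1.2 extends their degree one result to AF cores.

Taking $g\ge1$ and $\vec m=0$ in Theorem 1.3 shows that the conventional type I vortex of any degree is the unique *global* minimizer. This is the behavior expected since Jaffe & Taubes [JT], and we know of no earlier proof. The constant $1/2$ cannot be improved in a statement covering all $g$ and $d$, by [GS]. At $\kappa^2=1/2$ uniqueness can fail, by [T].

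We do not decide whether the degree one vortex is a global minimizer when $\kappa^2>1/2$. For conventional vortices with large $\kappa$ see [R], and for the problem without magnetic field see [Mi], [CLWY] and [IN].

When $\kappa=\infty$, the second variation is a sum of squares [ABG1]. The magnetic field adds an indefinite term, which we control by dilating the solution. For normal cores, radial derivatives of the profiles already give a positive supersolution (compare [Mu]). For AF cores, dilation produces a term of the wrong sign. We remove it by subtracting the solution of an auxiliary linear system, and the main point is to prove that the first component of that solution is positive.

Section 2 collects properties of admissible solutions. Section 3 proves nondegeneracy, and Section 4 deduces Theorem 1.1. Theorems 1.2 and 1.3 are proved in Sections 5 and 6. The a priori estimates are deferred to Section 7.

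## 2 Solutions of the Ginzburg–Landau system

### 2.1 Preliminaries

When no measure is displayed, $\int$ means $\int_0^\infty\cdots\,r\,dr$, and $L^2$ refers to this measure. We write

$$
\lambda=\kappa^2,\quad a=d-S,\quad h=\frac{S'}r,\quad N=1-f^2-m^2,\quad U=\frac{a^2}{r^2},\quad c=\frac{2af}{r}.
$$

The second equation of (GL) then reads $h'=-af^2/r$.

Let $H$ be the space of radial functions in $H^1(\mathbb R^2)$, and let $X=\{u\in H:\int u^2/r^2<\infty\}$. The space $X$ embeds in $L^\infty$, and $C_0^\infty((0,\infty))$ is dense in it. Fix a smooth cutoff $\eta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set

$$
Y=\{(\eta+u,\ d\eta+rv,\ m):\ u,v\in X,\ m\in H\}.
$$

For symmetric configurations $\mathcal F=2\pi\mathcal E$, where

$$
\mathcal E(f,S,m)=\frac12\int\Big\{f'^2+Uf^2+h^2+m'^2+\lambda gm^2+\frac\lambda2N^2\Big\}.
$$

We use the following facts from [ABG1, Section 2, Proposition 5.4 and Section 6.3].

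**Proposition 2.1.**

1. *$\mathcal E$ is smooth on $Y$ and attains its minimum. The admissible solutions are its critical points with $f,m\ge0$. Any subset of $Y$ on which $f\ge0$, $m=0$ and $\mathcal E\le C$ is bounded.*
2. *An admissible solution satisfies $0<f<1$, $0<N<1$, $0<a<d$ and $h>0$ for $r>0$. Either $m\equiv0$, or $m>0$ on $[0,\infty)$. The functions $1-f$, $a$, $m$ decay exponentially. Near the origin, $f$ is comparable to $r^d$ and $S$ to $r^2$.*
3. *An admissible solution satisfies $\lambda\int(gm^2+\frac12N^2)=\int h^2$.*

By the equations, the derivatives also decay exponentially. Near the origin, $f'$ and $(rf')'$ are $O(r^{d-1})$, and $m'=O(r)$.

### 2.2 The second variation

At an admissible solution, the second variation of $\mathcal E$ in the direction $(u,rv,w)$ is

$$
Q[u,v,w]=B[u,w]+M[v]-2\int cuv,
$$

where

$$
B[u,w]=\int\big\{u'^2+(U-\lambda N)u^2+w'^2+\lambda(g-N)w^2+2\lambda(fu+mw)^2\big\},
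$$

$$
M[v]=\int\Big\{v'^2+\frac{v^2}{r^2}+f^2v^2\Big\}.
$$

We denote the corresponding bilinear forms by $B(\cdot\,;\cdot)$ and $M(\cdot\,;\cdot)$. Their operators are $\mathcal Mv=-\Delta v+(r^{-2}+f^2)v$ and

$$
\mathcal L(u,w)=\begin{pmatrix}-\Delta u+(U-\lambda N)u+2\lambda f(fu+mw)\\ -\Delta w+\lambda(g-N)w+2\lambda m(fu+mw)\end{pmatrix}.
$$

The form $M$ is coercive on $X$. *At a normal core we take $w=0$ throughout Sections 2 and 3.* The next two lemmas adapt arguments from [ABG1].

**Lemma 2.2.** *The form $B$ is coercive on $X\times H$.*

**Proof.** Use the equations for $f$ and $m$ with test functions $u^2/f$ and $w^2/m$. By density and Fatou's lemma,

$$
B[u,w]\ge\int\big\{f^2((u/f)')^2+m^2((w/m)')^2+2\lambda(fu+mw)^2\big\},
$$

where the middle term is omitted if $m\equiv0$. Since $f\notin X$, the right side vanishes only for $u=w=0$. Moreover, $B$ differs by a weakly continuous form from the equivalent squared norm $\int\{u'^2+(U+2\lambda)u^2+w'^2+\lambda gw^2\}$. Positivity therefore implies coercivity. ∎

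**Lemma 2.3.** *Every admissible solution has $f'>0$ for $r>0$. If $m>0$, then $m'<0$ for $r>0$.*

**Proof.** Differentiating (GL) gives

$$
\mathcal L(f',m')=\Big(-\frac{f'}{r^2}-U'f,\ -\frac{m'}{r^2}\Big),\qquad U'<0. \tag{2.1}
$$

Near the origin $(rf')'>0$, so $f'>0$ there. We may thus test (2.1) with $u=\min(f',0)\in X$ and $w=\max(m',0)\in H$. The cross terms $2\lambda fm\,[(f'-u)w+(m'-w)u]$ are nonnegative, so

$$
0\le B[u,w]\le-\int\frac{u^2+w^2}{r^2}.
$$

Hence $f'\ge0\ge m'$. The strong maximum principle, applied to each equation in (2.1), makes these inequalities strict. ∎

## 3 Nondegeneracy of solutions of (GL)

**Theorem 3.1.** *For all $\kappa,g>0$, the form $Q$ is coercive on $X\times X\times H$ at every AF core solution. At a normal core it is coercive on $X\times X\times\{0\}$.*

We need two lemmas, in which $m>0$.

**Lemma 3.2.** *The function $k=rm^2\,(f'/f-m'/m)$ satisfies $k'<0$ on $(0,\infty)$.*

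**Proof.** Let $T=f/m$ and $W=a^2-\lambda gr^2$, so that $W'<0$. Eliminating $N$ between the equations for $f$ and $m$ gives

$$
r(rm^2T')'=Wm^2T .
$$

The function $\Gamma=(rT')^2-WT^2$ tends to zero at the origin, and

$$
\Gamma'=-4\frac{m'}m(rT')^2-W'T^2>0 .
$$

Hence $\Gamma>0$. Since $k=rm^2T'/T$, we obtain $rk'=-m^2\Gamma/T^2<0$. ∎

By Lemma 2.2, there is a unique $(\bar p,\bar q)\in X\times H$ with

$$
\mathcal L(\bar p,\bar q)=2\lambda N\,(f,m). \tag{3.1}
$$

Set $p=f+\bar p$ and $q=m+\bar q$.

**Lemma 3.3.** *We have $p>0$ on $(0,\infty)$.*

**Proof.** Since $\mathcal L(f,m)=2\lambda(1-N)(f,m)$, we have $\mathcal L(p,q)=2\lambda(f,m)$. Put

$$
\varphi=p/f,\qquad \omega=q/m,\qquad D=f^2\varphi+m^2\omega .
$$

The system becomes

$$
(rf^2\varphi')'=2\lambda rf^2(D-1),\qquad (rm^2\omega')'=2\lambda rm^2(D-1). \tag{3.2}
$$

We first record the behavior at the endpoints. The function $D$ is bounded, because $\bar p\in X$ and $\bar q$ is bounded by elliptic regularity. So both fluxes in (3.2) have limits at $0$, and the second has a limit at $\infty$. These limits vanish, since $fp'-pf'$ and $mq'-qm'$ belong to $L^2$. It follows that $\varphi'$ and $\omega'$ are $O(r)$ near $0$, so $\varphi$ and $\omega$ extend continuously to $r=0$. At infinity, $\varphi\to1$, while $rm^2\varphi'$ and $k$ tend to zero.

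Eliminating $D$ from (3.2) gives

$$
\big(rm^2(\omega'-\varphi')\big)'=2k\varphi'. \tag{3.3}
$$

Suppose that $\varphi\le0$ somewhere. Then $\varphi$ attains a nonpositive minimum at some $r_0\ge0$. Integrating (3.3) over $(r_0,\infty)$ and using Lemma 3.2, we find

$$
rm^2(\omega'-\varphi')\big|_{r=r_0}=2\int_{r_0}^\infty k'\,\big(\varphi-\varphi(r_0)\big)\,dr<0 .
$$

Therefore $r_0>0$. As $r_0$ is an interior minimum, we conclude that

$$
\omega'(r_0)<0,\qquad D(r_0)\ge1. \tag{3.4}
$$

In particular $\omega(r_0)>0$, and the maximum of $\omega$ on $[0,r_0]$ is attained at some $r_1<r_0$, with $\omega(r_1)>\omega(r_0)$. The second equation in (3.2) gives $D(r_1)\le1$, also when $r_1=0$.

On the other hand, Lemma 2.3 and $\varphi(r_0)\le0$ give

$$
f^2(r_1)\varphi(r_1)\ge f^2(r_1)\varphi(r_0)\ge f^2(r_0)\varphi(r_0),\qquad m^2(r_1)\omega(r_1)>m^2(r_0)\omega(r_0).
$$

Adding these yields $D(r_1)>D(r_0)\ge1$, a contradiction. ∎

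**Proof of Theorem 3.1.** Let $v_1=S'$, which is positive and belongs to $X$. Applying $r\partial_r$ to (GL) gives

$$
\mathcal L(rf',rm')=\big(cv_1+2\lambda Nf,\ 2\lambda(N-g)m\big),\qquad \mathcal Mv_1=c\,(rf'+f). \tag{3.5}
$$

If $m>0$, set $(u_1,w_1)=(rf'-\bar p,\ rm'-\bar q)\in X\times H$. By (3.1), $\mathcal L(u_1,w_1)=(cv_1,-2\lambda gm)$. If $m\equiv0$, set $(u_1,w_1)=(rf',0)$ and $p=f$. In both cases $p>0$, and

$$
B(u_1,w_1;u,w)\ge\int cv_1u\quad\text{whenever }u\ge0\ge w,\qquad \mathcal Mv_1=c\,(u_1+p). \tag{3.6}
$$

Define

$$
\mu=\sup\frac{2\int cuv}{B[u,w]+M[v]}>0 .
$$

Since $Q\ge(1-\mu)(B+M)$, it is enough to show that $\mu<1$.

The function $c$ is bounded and tends to zero at infinity, so the supremum is attained. Replacing a maximizer by $(|u|,|v|,-|w|)$ does not decrease the quotient. We may therefore assume that $u,v\ge0\ge w$, with $u,v\not\equiv0$. The Euler–Lagrange equations are

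$$
\mu\mathcal L(u,w)=(cv,0),\qquad\mu\mathcal Mv=cu .
$$

Test them with $(u_1,w_1)$ and $v_1$ respectively, and use (3.6):

$$
\int cvu_1\ge\mu\int cv_1u,\qquad \int cv_1u=\mu\int cv\,(u_1+p)>\mu\int cvu_1 .
$$

Since $\int cv_1u>0$, we obtain $\mu^2<1$. ∎

## 4 Bifurcation from the normal cores

The following result is proved in Section 7.

**Proposition 4.1.** *The admissible solutions with $(\kappa,g)$ in a compact subset of $(0,\infty)^2$ form a compact subset of $Y$.*

We also need to know that admissibility persists under perturbation. The operator $-\Delta-\lambda N$ on radial functions has essential spectrum $[0,\infty)$. Its ground state is simple, isolated and positive [ABG1, Lemma 4.2].

**Lemma 4.2.** *Consider critical points of $\mathcal E$ which are close, in $Y$ and in $(\kappa,g)$, to a given admissible solution. They satisfy $f\ge0$. If $-\lambda g$ is the lowest eigenvalue of $-\Delta-\lambda N$ at the given solution, then $m$ does not change sign.*

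**Proof.** Since $X\subset L^\infty$, the function $f$ can be negative only in a small interval $(0,\delta)$, where $U>\lambda\ge\lambda N$. Testing its equation with $\min(f,0)$ gives $f\ge0$.

The min–max values of $-\Delta-\lambda N$ depend continuously on $\lambda N\in L^2$. Hence the second of them remains above $-\lambda g$. If $m\not\equiv0$, it is an eigenfunction with eigenvalue $-\lambda g$, so it is a ground state. ∎

By Theorem 3.1, Proposition 4.1, Lemma 4.2 and the Implicit Function Theorem, the number of normal core solutions is finite and locally constant in $\kappa$. It equals one for $\kappa^2\ge2d^2$ by [ABG2], and hence for every $\kappa$. This recovers the uniqueness of positive normal cores proved in [Mu].

Denote this solution by $(\tilde f,\tilde S,0)$. Let $-\lambda g^*$ be the lowest eigenvalue of $-\Delta-\lambda(1-\tilde f^2)$, with eigenfunction $w_*>0$. Then $0<g^*<1$.

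### 4.1 Local bifurcation at $g^*$

In this subsection $f,a,U,c$ and $N=1-f^2$ refer to the normal core. For $u,v\in X$ and $\tau\in\mathbb R$, put

$$
B_*[u,\tau]=\int\big\{u'^2+(U-\lambda N)u^2+2\lambda(fu+\tau w_*^2)^2\big\},\qquad Q_*=B_*+M-2\int cuv .
$$

**Lemma 4.3.** *The form $Q_*$ is coercive.*

**Proof.** We repeat Section 3 with $w_*$ in place of $m$, and with $w$ restricted to the line $\mathbb Rw_*$. The form $B_*$ is coercive, as in Lemma 2.2.

We have $(rw_*')'=\lambda r(g^*-N)w_*$, where $g^*-N$ is increasing. Since $rw_*'$ vanishes at $0$ and $\infty$, it follows that $w_*'<0$. The proof of Lemma 3.2 therefore applies to the pair $(f,w_*)$.

Define $(\bar p,\bar\tau)\in X\times\mathbb R$ by

$$
B_*(\bar p,\bar\tau;u,\tau)=2\lambda\int N(fu+\tau w_*^2)\qquad\text{for all }(u,\tau).
$$

Set $p=f+\bar p$, $\varphi=p/f$ and $D=f^2\varphi+\bar\tau w_*^2$. Then the first equation of (3.2) holds, and $\int w_*^2(D-1)=0$. Define $\omega'$ by

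$$
rw_*^2\omega'=2\lambda\int_0^rw_*^2(D-1)\,s\,ds .
$$

This flux vanishes at both endpoints, and (3.3) holds.

A nonpositive minimum of $\varphi$ at $r_0$ would again give $r_0>0$ and (3.4), and hence $\bar\tau>0$. Monotonicity of $f$ and $w_*$ would then give $D\ge D(r_0)\ge1$ on $(0,r_0)$. This contradicts $\omega'(r_0)<0$. Thus $p>0$.

Applying $r\partial_r$ to the equation for $w_*$ and testing with $w_*$ gives $\int rff'w_*^2=\int(N-g^*)w_*^2$. Together with (3.5) for the normal core, this yields

$$
B_*(rf'-\bar p,-\bar\tau;u,\tau)=\int cv_1u-2\lambda g^*\tau\int w_*^2 .
$$

So (3.6) holds, and the proof ends as for Theorem 3.1. ∎

At the normal core, the second variation splits into a coercive $(u,v)$ block and the operator $-\Delta+\lambda(g-N)$. At $g=g^*$ it is Fredholm of index zero, with kernel spanned by $(0,0,w_*)$. The transversality condition of Crandall & Rabinowitz [CR] holds because $\lambda\int w_*^2\ne0$.

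Thus the nearby critical points other than the normal core form a smooth curve. We parametrize it by $s=\int mw_*/\int w_*^2$. The symmetry $m\mapsto-m$ gives

$$
f=\tilde f+s^2u+O(s^4),\qquad S=\tilde S+s^2rv+O(s^4),
$$

$$
m=sw_*+O(s^3),\qquad g=g^*+\gamma s^2+O(s^4). \tag{4.1}
$$

Put $E=\tilde fu+\frac12w_*^2$. The first two equations at order $s^2$, and the third at order $s^3$ tested with $w_*$, give

$$
-\Delta u+(U-\lambda N)u+2\lambda\tilde fE=cv,\qquad\mathcal Mv=cu,\qquad\gamma\int w_*^2=-2\int w_*^2E .
$$

Consequently

$$
0<Q_*[u,v,\tfrac12]=\lambda\int w_*^2E=-\frac{\lambda\gamma}2\int w_*^2 .
$$

Hence $\gamma<0$. This determines the sign left open in [ABG1, Remark 4.3].

### 4.2 Global bifurcation

**Proof of Theorem 1.1.** Let $n(g)$ be the number of AF core solutions. For each of them, $-\lambda g$ is the lowest eigenvalue of $-\Delta-\lambda N$. So a sequence of AF core solutions can converge to the normal core only if $g\to g^*$.

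By Proposition 4.1, Theorem 3.1 and Lemma 4.2, the function $n$ is therefore finite and locally constant on $(0,\infty)\setminus\{g^*\}$.

The identity $\int m'^2=\lambda\int(N-g)m^2$ shows that $n(g)=0$ for $g\ge1$, and hence for all $g>g^*$. An AF core solution at $g^*$ could be continued to larger $g$, so $n(g^*)=0$ as well. This proves (1).

By compactness, all AF core solutions approach the normal core as $g\uparrow g^*$. They must then lie on the curve (4.1), with $s>0$. Conversely, these points of the curve are admissible by Lemma 4.2. Since $\gamma<0$, we get $n(g)=1$ just below $g^*$, and therefore on all of $(0,g^*)$. The expansion in (3) follows, with $w_0=|\gamma|^{-1/2}w_*$.

If $(f,S,m)$ minimizes $\mathcal E$, then $(|f|,S,|m|)$ is an admissible minimizer. For $g<g^*$ it is not the normal core, where $Q[0,0,w_*]<0$. This proves (2).

Finally, smoothness in $g$ follows from the Implicit Function Theorem. The derivative

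$$
(u,v,w)=(\partial_gf,\ r^{-1}\partial_gS,\ \partial_gm)
$$

is the unique minimizer of $Q[u,v,w]+2\lambda\int mw$. Comparison with $(|u|,|v|,-|w|)$ gives $u,v\ge0\ge w$. The strong maximum principle, applied successively to $w$, $u$ and $v$, makes these inequalities strict. ∎

**Remark 4.4.** The minimal energy $e(g)$ satisfies $e'(g)=\frac\lambda2\int m_g^2$ below $g^*$, and is constant above $g^*$. Thus $e$ is $C^1$, while $e''$ has a nonzero jump at $g^*$. The transition is exactly of second order.

## 5 Stability in degree one

**Proof of Theorem 1.2.** We use the gauge fixing and the comparison of Fourier modes from [GS], followed by a ground state substitution as in [WWY].

Write a perturbation as $(\xi,\alpha,\vec n)$, with $\xi=(u+iz)e^{i\theta}$ and $\vec n=w\vec m_0+\vec n^\perp$. The component $\vec n^\perp$ decouples. Its operator $-\Delta+\lambda(g-N)$ has the positive null function $m$. It is therefore nonnegative, and its kernel gives the rotations of $\vec m_0$.

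With $V=(a/r)e_\theta$, the rest of the second variation is

$$
\mathcal H=\int_{\mathbb R^2}\big\{|\nabla u-zV|^2+|\nabla z+uV-f\alpha|^2+2\alpha\cdot(z\nabla f-fuV)+(\operatorname{curl}\alpha)^2+R\big\}dx,
$$

where

$$
R=|\nabla w|^2+\lambda gw^2-\lambda N(u^2+z^2+w^2)+2\lambda(fu+mw)^2 .
$$

The form $\mathcal H$ is unchanged when a gauge mode $(i\chi\psi,\nabla\chi,0)$, $\chi\in H^2$, is added. Since $-\Delta+f^2$ is invertible, we may arrange that $\operatorname{div}\alpha=fz$. Under this condition $\mathcal H$ agrees with

$$
\begin{aligned}
\tilde{\mathcal H}&=\mathcal H+\int_{\mathbb R^2}(\operatorname{div}\alpha-fz)^2dx\\
&=\int_{\mathbb R^2}\big\{|\nabla u-zV|^2+|\nabla z+uV|^2+|\nabla\alpha|^2+f^2(|\alpha|^2+z^2)+4\alpha\cdot(z\nabla f-fuV)+R\big\}dx .
\end{aligned}
$$

Both forms split into Fourier modes. In mode $\ell\ge1$ we may take $u,\alpha_\theta,w$ proportional to $\cos\ell\theta$, and $z,\alpha_r$ proportional to $\sin\ell\theta$. The other parity is a rotation of this one. We use the same letters for the radial profiles.

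We compute with smooth profiles compactly supported in $(0,\infty)$. These are dense in each mode, because a point has zero capacity. The resulting lower bounds extend to $H^1$ by Fatou's lemma. Put $\beta=\alpha_r-(z/f)'$.

**Mode 0.** Removing $z$ by a gauge mode gives

$$
\mathcal H=2\pi\Big(Q[u,\alpha_\theta,w]+\int f^2\beta^2\Big),
$$

and Theorem 3.1 applies.

**Mode 1.** Put $q=r\alpha_\theta-z/f$ and $K=f^2/(1+r^2f^2)$. Removing $z$ and completing a square gives

$$
\frac{\mathcal H}{\pi}=B[u,w]+\int\Big\{\frac{u^2+w^2+f^2q^2-4afuq}{r^2}+Kq'^2+(f^2+r^{-2})\Big(\beta-\frac{q'}{1+r^2f^2}\Big)^2\Big\}.
$$

The translation mode has $(u,w,q)=(f',m',q_0)$, where $q_0=rh+a/r>0$. From $q_0'=-a(1+r^2f^2)/r^2$ and (2.1), we have

$$
-\frac1r(rKq_0')'+\frac{f^2q_0}{r^2}=\frac{2aff'}{r^2},\qquad \mathcal L(f',m')+\frac{(f',m')}{r^2}=\Big(\frac{2afq_0}{r^2},\,0\Big).
$$

Substitute $(u,w,q)=(f'\eta_1,m'\eta_2,q_0\eta_3)$ and integrate by parts:

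$$
\begin{aligned}
\frac{\mathcal H}{\pi}=\int\Big\{&f'^2\eta_1'^2+m'^2\eta_2'^2+Kq_0^2\eta_3'^2+2\lambda fmf'|m'|(\eta_1-\eta_2)^2\\
&+\frac{2aff'q_0}{r^2}(\eta_1-\eta_3)^2+(f^2+r^{-2})\Big(\beta-\frac{q'}{1+r^2f^2}\Big)^2\Big\}.
\end{aligned}
$$

By Lemma 2.3 this is nonnegative. It vanishes only if $(u,w,q,\beta)$ is a multiple of the corresponding quadruple for the translation mode.

**Modes $\ell\ge2$.** For given profiles, $\ell$ enters the integrand of $\tilde{\mathcal H}$ only through $r^{-2}$ times

$$
(\ell u+az)^2+(\ell z+au)^2+(\ell\alpha_r-\alpha_\theta)^2+(\ell\alpha_\theta-\alpha_r)^2+\ell^2w^2 .
$$

Since $0<a<1$, this exceeds its value at $\ell=1$ by at least $(\ell-1)^2(u^2+z^2+\alpha_r^2+\alpha_\theta^2+w^2)$. In mode 1 we have $\tilde{\mathcal H}\ge\mathcal H\ge0$. Thus $\tilde{\mathcal H}$ is positive on every nonzero perturbation in mode $\ell\ge2$.

It follows that $\mathcal H\ge0$. If $\mathcal H=0$, then after subtracting a translation mode we have $u=w=0$ and $\alpha=\nabla\chi$, with $\chi=z/f$. Since $\alpha\in H^1$ and $f\chi\in L^2(\mathbb R^2)$, we have $\chi\in H^2$. The perturbation is therefore a gauge mode. ∎

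## 6 Global minimality for $\kappa^2\le1/2$

Symmetrization does not lead directly to $\mathcal E$, but to a smaller functional $\mathcal E_0$. We first show that this relaxation does not lower the minimum when $\lambda\le1/2$. Throughout the section, $e=\min_Y\mathcal E$.

### 6.1 A relaxed energy

Put

$$
y=f'-\frac{af}r,\qquad b=h-\frac{1-f^2}2,\qquad\Phi(\rho,\sigma)=\frac\lambda2(1-\rho-\sigma)^2-\frac14(1-\rho)^2 .
$$

An integration by parts gives Bogomolny's identity [B] on $Y$:

$$
2\mathcal E=d+\int\big\{y^2+b^2+\Phi(f^2,m^2)+m'^2+\lambda gm^2\big\}. \tag{6.1}
$$

With $y_\pm=\max(\pm y,0)$, define

$$
2\mathcal E_0(f,a,m)=\int\Big\{y_+^2+\frac{2aff'}r+h^2+m'^2+\lambda gm^2+\frac\lambda2N^2\Big\}.
$$

On $Y$, this is the right side of (6.1) with $y_+^2$ in place of $y^2$.

Let $\mathcal A$ be the set of locally absolutely continuous functions $a:[0,\infty)\to[0,d]$ with $a(0)=d$ and $h=-a'/r\in L^2$. When $f,f'\ge0$, the expression $y_+^2+2aff'/r$ is convex and nondecreasing in $a\ge0$.

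**Proposition 6.1.** *Let $\lambda\le1/2$. Let $f\in\eta+X$ be nondecreasing, and let $m\in H$ be nonincreasing. There is $(\hat f,\hat S,m)\in Y$, with $\hat f\ge0$ and $\hat y\ge0$, such that for every $a\in\mathcal A$,*

$$
\mathcal E_0(f,a,m)\ge\mathcal E(\hat f,\hat S,m)+\frac{1-2\lambda}8\int(\hat f^2-f^2)^2 .
$$

**Proof.** The hypotheses imply $0\le f\le1$ and $m\ge0$. Hence

$$
\Theta=\partial_\rho\Phi(f^2,m^2)=(\tfrac12-\lambda)(1-f^2)+\lambda m^2
$$

is nonincreasing and belongs to $L^2$. We keep $\Theta$ fixed. For $0\le\varepsilon\le1$, $(\hat f,\hat S,0)\in Y$ and $\hat f\ge0$, set

$$
J_\varepsilon(\hat f,\hat S)=\int\big\{\hat y_+^2+\varepsilon\hat y_-^2+\hat b^2+\Theta\,(\hat f^2-1)\big\}.
$$

**Step 1: $J_\varepsilon$ has a minimizer when $\varepsilon>0$.** Let $\mathcal E_{1/2}$ be the energy of $(\hat f,\hat S,0)$ for $\lambda=1/2$. By (6.1),

$$
J_\varepsilon\ge\varepsilon(2\mathcal E_{1/2}-d)-\|\Theta\|_2\|1-\hat f^2\|_2,\qquad\|1-\hat f^2\|_2^2\le8\,\mathcal E_{1/2}.
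$$

So minimizing sequences are bounded in $Y$, by Proposition 2.1. Along a subsequence, $\hat y$, $\hat b$ and $1-\hat f^2$ converge weakly in $L^2$ to the corresponding quantities for the limit. The integrand is convex in these three quantities, so the limit is a minimizer.

**Step 2: every minimizer has $\hat y\ge0$.** Extend $J_\varepsilon$ to functions $\hat f$ of either sign by writing $\hat f_+^2$ for $\hat f^2$, both in $\hat b$ and in the last term. Replacing $\hat f$ by $\hat f_+$ does not increase the extended functional. So the minimizer satisfies the unconstrained Euler–Lagrange equations. With $z=\hat y_+-\varepsilon\hat y_-$ and $j=\hat b+\Theta$, these are

$$
(rz)'+\hat az=r\hat fj,\qquad\hat b'=\hat fz .
$$

In particular $z$ and $j$ are continuous on $(0,\infty)$, both lie in $L^2$, and $j'\le\hat fz$.

Suppose that $z(r_0)<0$, and let $(r_1,r_2)$ be the component of $\{z<0\}$ containing $r_0$. On this interval $j$ is nonincreasing. Put $G(r)=\exp\int_{r_0}^r\hat a(s)\,ds/s$, so that

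$$
(rGz)'=rG\hat fj .
$$

If $j(r_0)\le0$, then $rGz$ is nonincreasing on $[r_0,r_2)$, and so $r_2=\infty$. Since $\hat f\to1$, the function $j$ is strictly decreasing for large $r$. It is then bounded above by a negative constant near infinity, which contradicts $j\in L^2$.

If $j(r_0)>0$, then $rGz$ is nondecreasing on $(r_1,r_0]$, and so $r_1=0$. The function $G$ is bounded near the origin, because $\hat a(0)=d>0$. Hence $|z|\ge C/r$ there, with $C>0$, which contradicts $z\in L^2$.

**Step 3: conclusion.** By Step 2, $\min J_\varepsilon=\min J_1$ for all $\varepsilon\in(0,1]$. Let $(\hat f,\hat S)$ minimize $J_1$. If $(f,S,m)\in Y$, letting $\varepsilon\to0$ gives $J_0(f,S)\ge J_1(\hat f,\hat S)$. Since $\Phi$ is quadratic,

$$
\Phi(\hat f^2,m^2)=\Phi(f^2,m^2)+\Theta\,(\hat f^2-f^2)-\frac{1-2\lambda}4(\hat f^2-f^2)^2 .
$$

Together with (6.1), this proves the asserted inequality when $(f,d-a,m)\in Y$.

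For general $a\in\mathcal A$, let $a_R=\min\{a,\ d(2-r/R)_+\}$. Hardy's inequality $\int S^2/r^4\le\int h^2$ shows that $(f,d-a_R,m)\in Y$. Moreover,

$$
\mathcal E_0(f,a_R,m)\le\mathcal E_0(f,a,m)+O(R^{-2}).
$$

Let $R\to\infty$. ∎

### 6.2 Symmetrization

The level set argument below is in the tradition of Talenti [Ta]. We write $u^*$ for the symmetric decreasing rearrangement, and use its standard properties [LL].

**Proof of Theorem 1.3.** Let $(\psi,A,\vec m)$ be as in the theorem, with finite energy. Set

$$
F=\min(|\psi|,1),\qquad f=1-(1-F)^*,\qquad m=|\vec m|^* .
$$

Replacing $|\psi|$ by $F$ does not increase the potential term, and both $1-F$ and $|\vec m|$ belong to $H^1(\mathbb R^2)$. Since $d\ne0$, the smooth function $\psi$ has a zero, and so $f(r)\le Cr$. Thus $f$ and $m$ satisfy the hypotheses of Proposition 6.1.

The Pólya–Szegő inequality, and the fact that rearrangement is a contraction in $L^2$, give

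$$
\int_{\mathbb R^2}\Big\{|\nabla\vec m|^2+\lambda g|\vec m|^2+\frac\lambda2(1-|\psi|^2-|\vec m|^2)^2\Big\}dx\ge2\pi\int\Big\{m'^2+\lambda gm^2+\frac\lambda2N^2\Big\}. \tag{6.2}
$$

**Step 1: the magnetic field.** For $0<s<1$, let $\Omega_s=\{F<s\}$. This set is bounded, and we write its area as $\pi r(s)^2$. Choose an increasing family of measurable sets $G_r$, of area $\pi r^2$, with $G_{r(s)}=\Omega_s$. To obtain it, fill in each level set of $F$ of positive measure by intersecting it with growing discs. Define

$$
S_1(r)=\frac1{2\pi}\int_{G_r}\operatorname{curl}A\,dx,\qquad a=\min\{d,(d-S_1)_+\}.
$$

The Cauchy–Schwarz inequality on the sets $G_{r'}\setminus G_r$ shows that $a\in\mathcal A$, and that

$$
\int_{\mathbb R^2}(\operatorname{curl}A)^2dx\ge2\pi\int h^2. \tag{6.3}
$$

**Step 2: the kinetic energy.** Where $\psi\neq0$, put $V=\nabla\arg\psi-A$. On $\{0<F<1\}$ we have $|(\nabla-iA)\psi|^2=|\nabla F|^2+F^2|V|^2$.

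Almost every $s\in(0,1)$ is a regular value of $F$. For such $s$, the set $\Omega_s$ has smooth boundary and contains all zeros of $\psi$. Stokes' theorem shows that the circulation of $V$ along $\partial\Omega_s$ is $2\pi(d-S_1(r(s)))$.

Define, with integration by arc length,

$$
I(s)=\oint_{F=s}|\nabla F|,\qquad I^*(s)=2\pi r(s)f'(r(s)),\qquad\Lambda(s)=2\pi s\,a(r(s)).
$$

Then $s\oint_{F=s}|V|\ge\Lambda(s)$. The Pólya–Szegő inequality, applied to the truncation of $F$ between any two levels, gives $I\ge I^*>0$ for almost every $s$. By the coarea formula and Cauchy–Schwarz,

$$
\begin{aligned}
\int_{\mathbb R^2}|(\nabla-iA)\psi|^2dx&\ge\int_0^1\Big(I+\frac{\Lambda^2}I\Big)ds=\int_0^1\Big(2\Lambda+\frac{(I-\Lambda)^2}I\Big)ds\\
&\ge\int_0^1\Big(2\Lambda+\frac{(I^*-\Lambda)_+^2}{I^*}\Big)ds=2\pi\int\Big\{\frac{2aff'}r+y_+^2\Big\}.
\end{aligned}\tag{6.4}
$$

The last equality is the change of variables $s=f(r)$.

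Adding (6.2)–(6.4) and applying Proposition 6.1, we obtain

$$
\mathcal F(\psi,A,\vec m)\ge2\pi\,\mathcal E_0(f,a,m)\ge2\pi e .
$$

**Step 3: the case of equality.** Suppose that $\lambda<1/2$ and $\mathcal F=2\pi e$. Proposition 6.1 gives $\hat f=f$ and $\mathcal E(f,\hat S,m)=e$. So $(f,\hat S,m)$ is the symmetric minimizer of Theorem 1.1, and $\hat y\ge0$.

Both $a$ and $\hat a=d-\hat S$ minimize the strictly convex functional $\mathcal E_0(f,\cdot\,,m)$ on $\mathcal A$. Hence $a=\hat a$, and so $I^*\ge\Lambda$. Equality in (6.4) now forces $I=I^*$ almost everywhere.

Thus each compactly supported function $(s-F)_+$, $0<s<1$, has the same Dirichlet integral as its rearrangement. Also $f'>0$, by Lemma 2.3. The theorem of Brothers & Ziemer [BZ] states that, when the rearrangement has no critical set of positive measure between its extreme values, such a function is a translate of its rearrangement. After a translation we therefore have $|\psi|=f(|x|)$.

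Equality in the Cauchy–Schwarz inequality on circles gives $V=(a/r)e_\theta$. Hence $(\psi,A)$ is gauge equivalent to $(fe^{id\theta},\hat Se_\theta/r)$.

Since $1-f^2$ is strictly decreasing, equality in (6.2) implies $|\vec m|=m(|x|)$ [LL, Theorem 3.4]. It also implies $|\nabla\vec m|=|\nabla|\vec m||$. As $m$ is either positive or identically zero, $\vec m$ has constant direction. ∎

## 7 A priori estimates

**Proof of Proposition 4.1.** All constants below are uniform for $(\kappa,g)$ in the given compact set. Integrating by parts and using $h'=-af^2/r$, we get

$$
\int h^2=\int_0^\infty S'af^2\,dr\le\frac{d^2}2. \tag{7.1}
$$

By Proposition 2.1(3), $m$ and $N$ are bounded in $L^2$, and hence so is $1-f^2$. Since $f$ is increasing, $1-f^2\le C/r$.

Consequently there is a fixed $R$ such that $f^2\ge1/2$ and $N\le g/2$ for $r\ge R$. In this region,

$$
-\Delta m+\frac{\lambda g}2m\le0,\qquad-a''+\frac{a'}r+\frac a2\le0,\qquad-\Delta(1-f)+\lambda f(1+f)(1-f)=(\lambda m^2+U)f .
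$$

Comparison with exponentials gives uniform exponential decay of $m$ and $a$, and then of $1-f$. The equations give the same for the derivatives.

Near the origin, (7.1) yields $S(r)\le dr/2$, so that $a\ge1/2$ on $(0,1]$. For a fixed small $\delta$, we have $U>\lambda$ on $(0,\delta)$, and $(r/\delta)^{1/4}$ is a supersolution of $-\Delta+U-\lambda$ there. Therefore $f\le Cr^{1/4}$.

Since $h$ is decreasing, $h(1)\le2d$. Integrating the equations, we obtain on $(0,1]$

$$
h\le C,\qquad S\le Cr^2,\qquad|f'|\le Cr^{-3/4},\qquad|m'|\le Cr .
$$

By the Arzelà–Ascoli theorem, any sequence of admissible solutions has a subsequence converging in $C^2_{\rm loc}((0,\infty))$. The bounds above and dominated convergence give convergence in $Y$. The limit is a critical point with $f,m\ge0$, and so it is admissible. ∎
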